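\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Jt}{\mathcal{J}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Betti Numbers of Needlet Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of connected components and of holes in the excursion sets of Gaussian needlet fields on the sphere, with frequency $n$ and bandwidth $W=o(n)$. These fields include random spherical harmonics, the scalar $E$ and $M$ maps produced by mixed needlets, and the modulus of spin fields. At every non-zero threshold we prove that the counts are asymptotically linear functions of the sample angular power spectra. We obtain a central limit theorem, with variance of order $n^{3}/W$, wherever the mean density has non-zero derivative, and we verify this condition on ranges of thresholds. At the zero threshold we prove that the number of nodal domains of a random spherical harmonic of degree $n$ has variance at least $cn$. We describe consequences for temperature and polarization data.

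\begin{itemize}
\item Keywords and phrases: Random Spherical Harmonics, Spin Random Fields, Mixed Needlets, Betti Numbers, Nodal Domains, Central Limit Theorem, Cosmic Microwave Background Radiation
\item AMS Classification: 60G60, 60F05, 60D05, 42C40, 33C55, 62M15
\end{itemize}
\end{abstract}

\section{Introduction and motivations}

Observations of the Cosmic Microwave Background consist of a scalar temperature field and a polarization field of spin two. Needlets isolate a band of frequencies in such data. The spin needlets of \cite{gm1} return a spin field, while the mixed needlets of Geller and Marinucci \cite{gm2} return two scalar fields, carrying the electric and the magnetic component. In \cite{gm2} these are used to estimate spectra and cross-spectra, and tests of Gaussianity are proposed as a further aim. Among the statistics used for such tests are the Betti numbers of excursion sets, that is, the numbers of connected components and of holes \cite{pranav}. Their distribution is found in practice by simulation.

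For \emph{local} functionals of excursion sets there is a detailed theory. For a random spherical harmonic, the area \cite{mw} and the Euler characteristic \cite{cm} satisfy central limit theorems, and at all but a few thresholds they are asymptotically determined by the sample power spectrum. Betti numbers are not local, and much less is known. Nazarov and Sodin proved a law of large numbers for the number of nodal domains \cite{ns1}, and a lower bound $n^{\sigma}$ for its variance, with a small unspecified $\sigma>0$ \cite{ns2}; the order predicted in \cite{bs} is $n^{2}$. For the random plane wave in a box of side $L$, Beliaev, McAuley and Muirhead showed that the number of components has variance $O(L^{3})$ \cite{bmm4}, and at least $cL^{3}$ at certain thresholds \cite{bmm2}. Their central limit theorem \cite{bmm3} requires rapidly decaying correlations. Limit theorems under long-range dependence are available for the lattice free field \cite{mm}. For spin fields, the expected Betti numbers were studied in \cite{lmrs}. To our knowledge, no central limit theorem was known for either Betti number of a random spherical harmonic, scalar or spin, at any fixed threshold.

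The purpose of this paper is to prove such theorems. Let $f$ be a random spherical harmonic of degree $n$ and unit variance, and let $N(u)$ be the number of components of $\{f\geq u\}$. Write $c(u)=\lim \Ex N(u)/(4\pi n^{2})$. We show that for every $u\neq0$
\[
N(u)-\Ex N(u)=-2\pi n^{2}\,u\,c'(u)\Big(\frac{1}{4\pi}\int_{\Sp}f^{2}-1\Big)+o_{L^{2}}(n^{3/2}).
\]
Hence $N(u)$ is asymptotically Gaussian, with variance $4\pi^{2}u^{2}c'(u)^{2}n^{3}$, whenever $c'(u)\neq0$; this is the case for all $u<0$ and all $u>1$. Theorem \ref{main} gives the general result, for both Betti numbers, for all bandwidths $W=o(n)$, and for the modulus of spin fields with arbitrary proportions of $E$ and $M$ modes. At $u=0$ we do not obtain a limit law or the conjectured variance. We do raise the lower bound of \cite{ns2} to $cn$ (Theorem \ref{nodal}).

Several ingredients have earlier sources. Writing the derivative of a topological functional as a sum over critical points, and combining this with Ornstein--Uhlenbeck interpolation, is the method of \cite{bmr,bmm4}. Bounding non-local saddles by a boundary count goes back to \cite{bk} and is used in \cite{bmm1}. A rescaling of finitely many Fourier--Bessel modes appears in \cite{bmm2}. We combine the last two ideas to show that the effect of a saddle is determined locally at every non-zero threshold. In the scalar case this could also be deduced from the percolation theorem of \cite{mrv}; our argument needs no percolation input, and so it covers spin fields. The role of saddles with small critical values in the nodal problem was identified in \cite{bs,ns2}.

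The paper is organized as follows. Section 2 introduces the fields and their local limit. Section 3 expresses the derivative of a Betti number through critical points and bounds the variance. Section 4 is devoted to localization, Section 5 to the central limit theorem, and Section 6 to nodal domains. Statistical applications are given in Section 7.

\section{Spin functions and needlet fields}

\subsection{Some definitions}

Let $\{y_{lm}\}$ be a real orthonormal basis of spherical harmonics. For independent standard Gaussian variables $\xi^{A}_{lm}$, set
\[
f_{A}=\sum_{l}\Big(\frac{4\pi w_{l}^{A}}{2l+1}\Big)^{1/2}\sum_{m}\xi^{A}_{lm}\,y_{lm},\qquad A=E,M.
\]
The weights depend on a parameter $n\to\infty$, and we assume throughout the following.

\begin{condition}\label{cond}
There are $1\leq W=W_{n}=o(n)$ and a constant $C_{0}$ such that $0\leq w_{l}^{A}\leq C_{0}/W$, and $w_{l}^{A}=0$ for $|l-n|>W$. Moreover $\sum_{l}(w_{l}^{E}+w_{l}^{M})=1$ and $\sum_{l}w_{l}^{E}\to p\in[0,1]$.
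\end{condition}

We consider two cases.
\begin{itemize}
\item In the \emph{scalar case}, $w^{M}=0$, $f=f_{E}$, $w_l=w_l^E$ and $A(u)=\{f\geq u\}$ for $u\in\mathbb{R}$. The choice $w_{n}=1$, $W=1$ is the random spherical harmonic of degree $n$.
\item In the \emph{spin case}, $s\geq2$ is fixed, $F=U(f_{E}+if_{M})$ and $A(u)=\{|F|\geq u\}$ for $u>0$. Here $U$ is the unitary map $Y_{lm}\mapsto Y_{lm,s}$ on which mixed needlets are based \cite{gm2}. On harmonics of degree $l$ it equals $\{(l-s)!/(l+s)!\}^{1/2}\eth^{s}$.
\end{itemize}
Up to normalization, $f_{E}$ and $f_{M}$ are the maps of mixed needlet coefficients, and $F$ is the map of spin needlet coefficients, for a window $b((l-n)/W)$. The weights are then proportional to $b^{2}((l-n)/W)(2l+1)C_{l}^{A}$. Needlets with narrow windows are studied in \cite{dmt}.

Fix real numbers $\alpha,\beta$. Our object of study is
\[
N(u)=\alpha\,b_{0}(A(u))+\beta\,b_{1}(A(u)).
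\]
The choices $(1,0)$, $(0,1)$ and $(1,1)$ count components, holes and boundary curves. In the proofs we replace $b_{1}$ by $b_{0}-\chi$, where $\chi$ is the Euler characteristic; this changes it by at most one. Constants $C,c>0$ do not depend on $n$.

\subsection{The lifted field}

In the scalar case put $P=\Sp$, $d=2$, $\omega=1$ and $X=f$. In the spin case, following \cite{lmrs}, we pass to a real field on a larger space. Let $P$ be the unit circle bundle of the spin $s$ line bundle, put $d=3$ and $\omega=2\pi$, and in a local frame define
\[
X(z,\psi)=\operatorname{Re}\big(e^{-i\psi}F(z)\big).
\]
For $u>0$ the set $\{X\geq u\}$ retracts along the fibres onto a copy of $A(u)$. In both cases, therefore, $N(u)$ can be computed from $\{X\geq u\}$.

\emph{From now on lengths on the sphere are multiplied by $n$}, while fibres have length $2\pi$. Thus $P$ has volume $|P|=4\pi n^{2}\omega$, and $SO(3)$ acts on it transitively by isometries which preserve the law of $X$.

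The variables $\xi^{A}_{lm}$ with $w_{l}^{A}>0$ form a standard Gaussian vector $\xi$ in a Euclidean space $\Hs$, with $\dim\Hs\leq CnW$. Write
\[
X(R)=\langle\xi,Z_{R}\rangle,\qquad K(R,R')=\langle Z_{R},Z_{R'}\rangle,\qquad h(R)=\langle h,Z_{R}\rangle\quad(h\in\Hs).
\]
Put $I=n/W$, so that $I\to\infty$. Condition \ref{cond} gives $\int_{P}h^{2}\leq CI|h|^{2}$. Consequently
\begin{equation}\label{op}
\Big|\int_{P}G(R)Z_{R}\,dR\Big|^{2}\leq CI\int_{P}G^{2},\qquad \int_{P}K(R,R')^{2}dR'\leq CI.
\end{equation}
Cover $P$, with bounded overlap, by $O(n^{2})$ balls $\Delta$ of a fixed small diameter $\delta_{0}$. Since $h$ has degree at most $2n$, the $L^{2}$ norms of its derivatives in the dilated metric are bounded by multiples of its $L^{2}$ norm. The Sobolev inequality on each ball gives
\begin{equation}\label{pp}
\sum_{\Delta}\sup_{\Delta}h^{2}\leq CI|h|^{2}.
\end{equation}

For $x,y\in\Sp$ let $r(x,y)$ be the distance from $y$ to $\{x,-x\}$; for points of $P$ we apply $r$ to the base points. For fixed $m,m'$, Wigner's functions satisfy $|d^{l}_{mm'}(\vartheta)|\leq C(l\sin\vartheta)^{-1/2}$, by the classical estimate for Jacobi polynomials \cite[Theorem 7.32.2]{sz}. Applying this to $d^{l}_{00}$ or $d^{l}_{s,\pm s}$, we get
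\begin{equation}\label{decay}
|K(R,R')|\leq C(1+r(R,R'))^{-1/2}.
\end{equation}

\subsection{The local limit}

Use normal coordinates $z\in\mathbb{R}^{2}=\mathbb{C}$ around a point of the sphere, and let $o\in P$ be the point $z=0$, $\psi=0$. The random plane wave is
\[
E_{\infty}=\sum_{m\in\mathbb{Z}}\zeta_{m}e_{m},\qquad e_{m}(\rho e^{i\theta})=J_{m}(\rho)e^{im\theta}.
\]
The \emph{modes} $\zeta_{m}$, $m\geq0$, are independent standard Gaussians, real for $m=0$ and complex otherwise, and $\zeta_{-m}=(-1)^{m}\overline{\zeta}_{m}$. Let $M_{\infty}$ be an independent copy, and put $\partial=\partial_{1}+i\partial_{2}$.

We have $P_{l}(\cos(\rho/n))\to J_{0}(\rho)$ with all derivatives, locally uniformly in $\rho$ and uniformly for $|l-n|\leq W$. Also $n^{-1}\eth$ tends to $\partial$, up to a phase which can be absorbed in the frame. Hence $X$ converges in law in every $C^{k}_{loc}$, and its covariance converges with all derivatives. The limit $X_{\infty}$ is $E_{\infty}$ in the scalar case. In the spin case it is
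\[
X_{\infty}=\operatorname{Re}(e^{-i\psi}F_{\infty}),\qquad F_{\infty}=\partial^{s}\big(\sqrt{p}\,E_{\infty}+i\sqrt{1-p}\,M_{\infty}\big).
\]
Since $\partial e_{m}=-e_{m+1}$, the Taylor coefficients of $1,z,\bar z,\bar z^{2}$ in $F_{\infty}$ come from the modes of orders $-s$, $1-s$, $-1-s$, $-2-s$. They are independent non-degenerate complex Gaussians, because $s\geq2$.

In particular the jet $\Jt(R)=(X(R),\nabla X(R))$ is non-degenerate, uniformly for large $n$. Let $p_{n}(v)$ be its density at $(v,0)$. The field conditioned on $\Jt(o)=(v,0)$ is
\[
X^{v}=\widetilde{X}+v\,K(o,\cdot)/K(o,o),
\]
where $\widetilde X$ is the residual of the regression of $X$ on $\Jt(o)$. If $v_{n}\to u$, then $X^{v_{n}}$ converges in law to the corresponding field $X_{\infty}^{u}$.

\begin{lemma}\label{nondeg}
The jets of $X_{\infty}$ at two points with distinct base points are jointly non-degenerate. Almost surely $o$ is a non-degenerate critical point of $X_{\infty}^{u}$, and there is no other critical point at level $u$.
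\end{lemma}

\begin{proof}
Apply a linear relation between the jets over $0$ and over $z\neq0$ to plane waves, in a component $E$ or $M$ of positive variance. This gives $Q_{1}(\theta)+Q_{2}(\theta)e^{iz\cdot(\cos\theta,\sin\theta)}\equiv0$, with trigonometric polynomials $Q_{1},Q_{2}$. The exponential is not a rational function of $e^{i\theta}$. Hence $Q_{1}=Q_{2}=0$, and the relation is trivial.

By Bulinskaya's lemma \cite[Proposition 6.11]{aw}, there is then no critical point at level $u$ over $z\neq0$. In the spin case, on the fibre over $0$ the field equals $u\cos\psi$. Finally, the Hessian determinant at $o$ is a polynomial in Gaussian variables. It is not identically zero: the mode of order $s+2$ (order $2$ in the scalar case) changes the traceless part of the spatial Hessian freely, and in the spin case $\partial_{\psi}^{2}X^{u}_{\infty}(o)=-u\neq0$.
\end{proof}

We shall use the following consequence of the Cauchy--Binet formula. Let $L:\Hs\to\mathbb{R}^{k}$ be linear, and condition $\xi$ on the values of some linear forms. Suppose that $h_{1},\dots,h_{k}$ have bounded norms and are annihilated by these forms. Then
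\begin{equation}\label{cb}
\text{the conditional density of }L\xi\text{ is at most }C/|\det(Lh_{1},\dots,Lh_{k})|.
\end{equation}

\begin{lemma}\label{two}
If $\delta_{0}$ is small and $n$ is large, then for $0<\tau\leq1$ and every value of $\Jt(o)$,
\[
\int_{\operatorname{dist}(o,R)\leq\delta_{0}}\Pb\big(|\nabla X(R)|\leq\tau\mid\Jt(o)\big)\,dR\leq C\tau^{d-1/2}.
\]
\end{lemma}

\begin{proof}
Any finite sum of modes of the limit field is the $C^{3}_{loc}$ limit of the fields of a bounded sequence in $\Hs$. Indeed, one takes combinations of the vectors which represent derivatives at $0$. By non-degeneracy, we may also match the value and the gradient of $f$ or $F$ at $0$ exactly.

In the scalar case this gives $h_{1},h_{2}$ with vanishing jet at $o$ and with Hessians close to those of $\operatorname{Re}z^{2}$ and $\operatorname{Im}z^{2}$. By (\ref{cb}), the probability at $z$ is at most $C\min(1,\tau^{2}/|z|^{2})$. Its integral is $O(\tau^{3/2})$.

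In the spin case take $h_{1},h_{2}$ with spin fields $\zeta\bar z^{2}+o(1)|z|^{2}+O(|z|^{3})$, for $\zeta=1,i$. For each unit vector $e$, take $h_{e}$ with spin field $i\,(e\cdot z)+O(|z|^{2})$. All the lifted fields have vanishing jet at $o$. At $(z,\psi)$ they behave as follows.
\begin{itemize}
\item The spatial gradients of $h_{1},h_{2}$ are $O(|z|)$ and have determinant at least $c|z|^{2}$ in absolute value. Their $\psi$-derivatives are $O(|z|^{2})$.
\item The spatial gradient of $h_{e}$ is $e\sin\psi+O(|z|)$. Its $\psi$-derivative is $(e\cdot z)\cos\psi+O(|z|^{2})$.
\end{itemize}
Apply (\ref{cb}) to the spatial gradient. Use $h_{1},h_{2}$ if $|\psi|\leq C|z|$, and two orthogonal choices of $e$ otherwise. This bounds the probability by $C\tau^{2}/(|z|^{2}+\psi^{2})$. Next apply (\ref{cb}) to the full gradient, with $h_{1},h_{2},h_{z/|z|}$. The determinant is at least $c|z|^{3}$ if $\delta_{0}$ is small, which gives the bound $C\tau^{3}/|z|^{3}$. Integrate the first bound over $|z|\leq\tau^{1/2}$ and the second over the rest. Both integrals are $O(\tau^{5/2})$.
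\end{proof}

\section{Critical points and variance bounds}

\subsection{Marks}

Suppose that $X$ is a Morse function. As the level decreases through a critical point $R$, the number of components of the excursion set changes by a \emph{mark} $\mu_{0}(R)$. The mark is $1$ at a local maximum. We call $R$ a \emph{saddle} if its Hessian has exactly one positive eigenvalue. Near a saddle the set $\{X>X(R)\}$ has two \emph{branches}; the mark is $-1$ if they belong to different components, and $0$ otherwise. All other marks are $0$. If several critical values coincide, as happens at antipodal points, we separate them by an arbitrarily small perturbation and average the marks over all orderings.

If the Hessian has $k$ positive eigenvalues, put $\mu(R)=(\alpha+\beta)\mu_{0}(R)-\beta(-1)^{k}$. For regular values $v$ we have $N(v)=\sum_{X(R)>v}\mu(R)$, the sum being over critical points. Let $\varphi$ be a smooth probability density with compact support, and set $N_{\varphi}=\int\varphi(v)N(v)dv$. We write $D$ for the gradient on $\Hs$.

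\begin{lemma}\label{deriv}
$N_{\varphi}$ is a Lipschitz function of $\xi$, and almost everywhere
\begin{equation}\label{DN}
DN_{\varphi}=\sum_{\nabla X(R)=0}\mu(R)\,\varphi(X(R))\,Z_{R}.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $n$ all the objects involved are semialgebraic, so $N(v)$ and the number of non-degenerate critical points are bounded. For every $\xi$, almost every $v$ is a regular value. Hence $N_{\varphi}$ is continuous.

By Sard's theorem, $X$ is Morse outside a semialgebraic null set of $\xi$. There the critical values are locally analytic in $\xi$, and the critical value at $R$ has gradient $Z_{R}$. After removing another semialgebraic null set, the ordering of the critical values is locally constant, ties included. Tied values then have equal gradients, and the total mark of each group of tied points is locally constant. If $\Phi(v)=\int_{-\infty}^{v}\varphi$, then $N_{\varphi}=\sum\mu(R)\Phi(X(R))$, and differentiation gives (\ref{DN}). This expression is bounded. Almost every line in a given direction meets the exceptional set in finitely many points, so $N_{\varphi}$ is Lipschitz.
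\end{proof}

Since $\Hs$ is finite-dimensional, the Kac--Rice formula \cite{aw} reduces to the area formula and holds with arbitrary Borel weights. Define
\[
M_{n}(v)=\mu(o)\,|\det\nabla^{2}X^{v}(o)|,\qquad\gamma_{n}(v)=\omega\,p_{n}(v)\,\Ex M_{n}(v),
\]
where the mark is computed for $X^{v}$. Here and below $v$ avoids a null set of levels, outside which $M_{n}(v)$ is defined almost surely for all $n$. Then
\begin{equation}\label{kr}
\Ex\sum_{\nabla X(R)=0}\mu(R)\,G(X(R))=4\pi n^{2}\int G(v)\gamma_{n}(v)\,dv.
\end{equation}

A fixed level $u$ is almost surely a regular value. We may therefore choose $\varphi=\varphi_{n}$, supported within $n^{-3}$ of $u$, such that $\|N_{\varphi}-N(u)\|_{2}\leq1$. \emph{This choice is kept from now on.}

\subsection{Ornstein--Uhlenbeck smoothing}

Put $\sigma=(1-e^{-2t})^{1/2}$, and let $T_{t}G(\xi)=\Ex'G(e^{-t}\xi+\sigma\xi')$ be the Ornstein--Uhlenbeck semigroup. Let $\Pi_{q}$ be the projection on the $q$-th Wiener chaos. We use the standard identities \cite{np}
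\begin{equation}\label{ou}
DT_{t}=e^{-t}T_{t}D,\qquad D\Pi_{q}=\Pi_{q-1}D,\qquad\Var G=2\int_{0}^{\infty}\Ex|DT_{t}G|^{2}dt.
\end{equation}
Apply the Kac--Rice formula in $\xi'$ to (\ref{DN}). Since $\Jt(o)$ and $\widetilde X$ are independent, we obtain
\begin{equation}\label{at}
T_{t}DN_{\varphi}=\int_{P}a_{t}(R)Z_{R}\,dR,\qquad a_{t}(o)=\int\varphi(v)\,k_{t}^{v}\;T_{t}M_{n}(v)\,dv.
\end{equation}
Here $k_{t}^{v}$ is the density at $(v,0)$ of $e^{-t}\Jt(o)+\sigma\Jt'(o)$, for fixed $\Jt(o)$. For $g\in SO(3)$, the variable $a_{t}(go)$ is the same functional of the rotated field.

\begin{lemma}\label{upper}
For all $t>0$ and large $n$,
\[
\Ex|T_{t}DN_{\varphi}|^{2}\leq Cn^{2}I\,(1+t^{-4/5}).
\]
Hence $\Var N(u)\leq Cn^{3}/W$. In the scalar case this includes $u=0$.
\end{lemma}

\begin{proof}
By (\ref{pp}) and duality, $|T_{t}DN_{\varphi}|^{2}\leq CI\sum_{\Delta}(\int_{\Delta}|a_{t}|)^{2}$. So it suffices to bound $\Ex(\int_{\Delta}|a_{t}|)^{2}$, and by Jensen's inequality we may fix $v$ in (\ref{at}). The marks are bounded, so on $\Delta$
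\[
|a_{t}(R)|\leq C\sigma^{-d-1}\,\Omega^{d}\exp\big(-c\,|e^{-t}\Jt(R)-(v,0)|^{2}/\sigma^{2}\big),
\]
where $\Omega=1+\sup_{\Delta}(|\Jt|+|\nabla^{2}X|)$ has Gaussian tails, uniformly in $n$. This settles the case in which $t$ is bounded away from zero.

For small $t$, fix a small $\varepsilon>0$ and put $\tau=\sigma^{1-\varepsilon}$. Let $\mathcal{E}_{R}$ be the event $|\Jt(R)-(e^{t}v,0)|\leq\tau$. The exponential above is smaller than any power of $\sigma$ outside $\mathcal{E}_{R}$, and so is the probability that $\Omega>\sigma^{-\varepsilon}$. Since $\Pb(\mathcal{E}_{R})\leq C\tau^{d+1}$, Lemma \ref{two} gives
\begin{align*}
\Ex\Big(\int_{\Delta}|a_{t}|\Big)^{2}&\leq C+C\sigma^{-2d-2-2d\varepsilon}\int_{\Delta}\int_{\Delta}\Pb(\mathcal{E}_{R}\cap\mathcal{E}_{R'})\,dR\,dR'\\
&\leq C+C\sigma^{-2d-2-2d\varepsilon}\tau^{2d+1/2}\leq C\sigma^{-3/2-C\varepsilon}.
\end{align*}
As $\sigma^{2}\asymp t$, this is $O(t^{-4/5})$ for small $\varepsilon$. The variance bound follows from (\ref{ou}).
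\end{proof}

\section{Localization}

In this section $u\neq0$. Suppose that $o$ is a saddle of $X_{\infty}^{u}$. For its two branches there are three possibilities:
\begin{enumerate}
\item[(i)] they belong to the same component of $\{X_{\infty}^{u}>u\}$;
\item[(ii)] they belong to different components, at least one of which is bounded;
\item[(iii)] they belong to different unbounded components.
\end{enumerate}
By Lemma \ref{nondeg}, the level $u$ is regular away from $o$. On each compact set, the excursion set at the level of the saddle is therefore stable under $C^{2}$-small perturbations which keep $o$ critical. In cases (i) and (ii), every such perturbation has $\mu_{0}(o)=0$ and $\mu_{0}(o)=-1$ respectively, whatever it does outside a large compact set. Only in case (iii) can the mark depend on the field arbitrarily far away. We now exclude this case.

\begin{lemma}\label{loc}
Case (iii) has probability zero.
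\end{lemma}

\begin{proof}
Put $q=\Ex[\,|\det\nabla^{2}X_{\infty}^{u}(o)|\,\mathbf{1}_{(iii)}]$; we must show that $q=0$. Fix $\rho\geq1$. Let $\mathcal{D}\subset P$ be the part of $P$ over the closed disc of radius $\rho$ centred at $z=0$. Let $B(v)$ be the number of components of $\{X\geq v\}\cap\mathcal{D}$ which meet $\partial\mathcal{D}$, and put $B_{\varphi}=\int\varphi(v)B(v)dv$. The constants in this proof do not depend on $\rho$.

As the level decreases, $B$ changes by at most one at a critical point of $X|_{\partial\mathcal{D}}$. In the interior it changes only at a saddle which joins two different components meeting the boundary, and there it drops by one. The proof of Lemma \ref{deriv} applies, and gives
\begin{equation}\label{DB}
DB_{\varphi}=-\sum_{\text{interior}}\nu(R)\varphi(X(R))Z_{R}+\sum_{\text{boundary}}\nu'(R)\varphi(X(R))Z_{R},
\end{equation}
with $0\leq\nu\leq1$ and $|\nu'|\leq1$. Put $\Sigma=\Ex\sum_{\text{interior}}\nu(R)\varphi(X(R))$.

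If a saddle in the interior of $\mathcal{D}$ has branches which are separated within distance $2\rho+1$ and both reach that distance, then $\nu=1$. In case (iii) this property holds and is stable. By the Kac--Rice formula, the convergence of $X^{v_{n}}$ and Fatou's lemma,
\begin{equation}\label{low}
\liminf_{n\to\infty}\Sigma\geq c\rho^{2}q.
\end{equation}

For an upper bound we differentiate along a dilation of the low modes. Let $L\subset\Hs$ be spanned by the vectors representing the real and imaginary parts of $\partial^{m}f_{A}(0)$, for $A=E,M$ and $0\leq m\leq3\rho+s$ (with $s=0$ in the scalar case). Then $k=\dim L\leq C\rho$. Let $\xi_{L}$ be the projection of $\xi$ on $L$, and write $X=X_{L}+X_{\perp}$ accordingly. In the limit these derivatives are the modes of order at most $3\rho+s$, up to constant factors. Since $|J_{m}(\rho')|\leq(e\rho/2m)^{m}$ for $0\leq\rho'\leq\rho$, we get
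\begin{equation}\label{tail}
\limsup_{n\to\infty}\ \sup_{\mathcal{D}}\Var X_{\perp}\leq Ce^{-c\rho}.
\end{equation}

Gaussian integration by parts gives
\begin{equation}\label{ibp}
\Ex\langle DB_{\varphi},\xi_{L}\rangle=\Ex\big[B_{\varphi}\,(|\xi_{L}|^{2}-k)\big].
\end{equation}
Now $B(v)$ is at most the number of critical points of $X|_{\partial\mathcal{D}}$. Conditioning on at most two linear forms leaves $\||\xi_{L}|^{2}-k\|_{2}\leq C\sqrt{k}$. By the Kac--Rice formula on $\partial\mathcal{D}$, the right side of (\ref{ibp}) is therefore $O(\rho^{3/2})$.

On the left side insert (\ref{DB}), noting that $\langle Z_{R},\xi_{L}\rangle=X(R)-X_{\perp}(R)$. The boundary sum contributes $O(\rho)$. In the interior sum, $X(R)$ contributes $-(u+o(1))\Sigma$, by the choice of $\varphi$. Conditionally on $\Jt(R)=(v,0)$, the $L^{2}$ norm of $X_{\perp}(R)$ is at most $C(\Var X_{\perp}(R))^{1/2}$. By (\ref{tail}), its contribution is $O(\rho^{2}e^{-c\rho})$ for large $n$. Altogether,
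\[
|u|\limsup_{n\to\infty}\Sigma\leq C\rho^{3/2}.
\]
With (\ref{low}) this gives $q\leq C\rho^{-1/2}$. Now let $\rho\to\infty$.
\end{proof}

Thus the mark of $o$ is defined almost surely for $X_{\infty}^{u}$, and it is stable. Let $M_{\infty}(u)$ and $\gamma(u)$ be the analogues of $M_{n}(u)$ and $\gamma_{n}(u)$ for the limit field. By Skorokhod's representation, for every sequence $v_{n}\to u$,
\begin{equation}\label{conv}
\big(X^{v_{n}},M_{n}(v_{n})\big)\to\big(X_{\infty}^{u},M_{\infty}(u)\big)\quad\text{in law},
\end{equation}
and all moments of $M_{n}(v_{n})$ are bounded. In particular $\gamma_{n}(v_{n})\to\gamma(u)$. The same stability shows that $\gamma$ is continuous at $u$.

\begin{lemma}\label{poly}
For each $t>0$ and $\varepsilon>0$ there are points $R_{1},\dots,R_{k}$, with coordinates independent of $n$, and a polynomial $Q$, such that
\[
\limsup_{n\to\infty}\|a_{t}(o)-Q(X(R_{1}),\dots,X(R_{k}))\|_{2}\leq\varepsilon.
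\]
\end{lemma}

\begin{proof}
Polynomials in finitely many point values are dense among the square integrable functionals of a continuous Gaussian field. So we can choose such a polynomial $Q_{0}$ with $\|M_{\infty}(u)-Q_{0}(\widetilde X_{\infty})\|_{2}<\eta$. By (\ref{conv}), for large $n$ we have $\|M_{n}(v)-Q_{0}(\widetilde X)\|_{2}<\eta$ for almost all $v$ in the support of $\varphi$.

In (\ref{at}), the operator $T_{t}$ is a contraction and $k_{t}^{v}\leq C(t)$. Also $T_{t}Q_{0}(\widetilde X)$ is a polynomial whose coefficients converge. Hence $a_{t}(o)$ is within $C(t)\eta+o(1)$ of a fixed continuous function, of polynomial growth, of $\Jt(o)$ and finitely many values of $X$. For the limit field, approximate this function in $L^{2}$ by a polynomial $Q$ in point values. The Gaussian vectors involved converge in law, with all moments, so the same $Q$ serves for large $n$.
\end{proof}

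\section{The central limit theorem}

The sample spectra and cross-spectra at multipole $l$ are constant multiples of $|\xi_{l}^{E}|^{2}$, $|\xi_{l}^{M}|^{2}$ and $\langle\xi_{l}^{E},\xi_{l}^{M}\rangle$, where $\xi_{l}^{A}=(\xi^{A}_{lm})_{m}$. Our main result is the following.

\begin{theorem}\label{main}
Assume Condition \ref{cond}. Let $u\neq0$ in the scalar case, and $u>0$ in the spin case.

(a) $\Ex N(u)/(4\pi n^{2})$ converges to a limit $c(u)$, which is continuously differentiable at these thresholds.

(b) There is a linear combination $L_{n}$ of the centred sample spectra and cross-spectra such that
\[
\Ex\big(N(u)-\Ex N(u)-L_{n}\big)^{2}=o(n^{3}/W).
\]

(c) If $c'(u)\neq0$, then $\Var N(u)\asymp n^{3}/W$ and
\[
\frac{N(u)-\Ex N(u)}{\sqrt{\Var N(u)}}\rightarrow_{d}\mathcal{N}(0,1).
\]

(d) In the scalar case one may take
\[
L_{n}=-2\pi n^{2}\,u\,c'(u)\,(S_{n}-1),\qquad S_{n}=\sum_{l}\frac{w_{l}|\xi_{l}|^{2}}{2l+1},
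\]
where $S_{n}$ is the average of $f^{2}$ over the sphere. Thus
\[
\Var N(u)=8\pi^{2}u^{2}c'(u)^{2}\,n^{4}\sum_{l}\frac{w_{l}^{2}}{2l+1}+o(n^{3}/W).
\]
\end{theorem}

\begin{proof}
(a) We have $|\gamma_{n}(v)|\leq Ce^{-cv^{2}}$. By (\ref{kr}) and dominated convergence, $c(u)=\int_{u}^{\infty}\gamma(v)dv$. Hence $c'=-\gamma$, which is continuous.

(b) The functional $N_{\varphi}$ is invariant under rotations, and so is each of its chaos components. As $\Hs$ contains no invariant vector, $\Pi_{1}N_{\varphi}=0$. By Schur's lemma, $\Pi_{2}N_{\varphi}$ is a linear combination of the centred sample spectra and cross-spectra; call it $L_{n}$. Write $\Pi_{\geq2}=\sum_{q\geq2}\Pi_{q}$. By (\ref{ou}) and (\ref{at}),
\[
\Var(N_{\varphi}-L_{n})=2\int_{0}^{\infty}e^{-2t}\,\Ex\Big|\int_{P}\Pi_{\geq2}a_{t}(R)\,Z_{R}\,dR\Big|^{2}dt.
\]
By Lemma \ref{upper} and dominated convergence, it suffices to show that the expectation is $o(n^{2}I)$ for each fixed $t$.

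Take $Q$ from Lemma \ref{poly}, and put $Q_{g}=Q(X(gR_{1}),\dots,X(gR_{k}))$ for $g\in SO(3)$. Write the integral over $P$ as $|P|$ times an integral for the Haar probability measure $dg$. By (\ref{op}), replacing $a_{t}(go)$ by $Q_{g}$ produces an error whose mean square is at most $C\varepsilon^{2}n^{2}I$ for large $n$.

Now $\Pi_{\geq2}Q_{g}$ is a sum of Wick monomials of degree at least two, with bounded coefficients. By Wick's formula,
\[
\Ex\Big|\,|P|\int\Pi_{\geq2}Q_{g}\,Z_{go}\,dg\Big|^{2}\leq C_{Q}|P|^{2}\int|K(o,go)|\sum_{i,j}K(R_{i},gR_{j})^{2}\,dg.
\]
Fix $\rho\geq1$. The set where $r(o,go)\leq\rho$ has Haar measure $O(\rho^{2}/n^{2})$. On its complement we use (\ref{decay}) for the first factor and (\ref{op}) for the second. The right side is thus at most $C_{Q}n^{2}(\rho^{2}+\rho^{-1/2}I)$. Divide by $n^{2}I$. Let $n\to\infty$, recalling that $I\to\infty$; then let $\rho\to\infty$ and finally $\varepsilon\to0$.

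(c) By integration by parts, (\ref{DN}) and (\ref{kr}),
\begin{equation}\label{radial}
\Cov(L_{n},|\xi|^{2})=\Cov(N_{\varphi},|\xi|^{2})=\Ex\langle DN_{\varphi},\xi\rangle=4\pi n^{2}\big(u\gamma(u)+o(1)\big).
\end{equation}
Since $\Var|\xi|^{2}\leq CnW$, this gives $\Var L_{n}\geq cn^{3}/W$ when $\gamma(u)\neq0$. The matching upper bound is Lemma \ref{upper}.

The variable $L_{n}$ is a centred quadratic form in $\xi$. By rotation invariance, each of its eigenvalues has multiplicity at least $2(n-W)+1$, which tends to infinity. Lyapunov's condition therefore holds, and $L_{n}/\sqrt{\Var L_{n}}\to_{d}\mathcal{N}(0,1)$. Part (b) completes the proof.

(d) Take $t=1$. By (\ref{ou}) and (\ref{at}),
\[
D\Pi_{2}N_{\varphi}=e\int_{P}\Pi_{1}a_{1}(R)\,Z_{R}\,dR.
\]
Replace $a_{1}$ by $Q_{g}$ as before. We have $\Pi_{1}Q_{g}=\sum_{i}\lambda_{i}f(gR_{i})$, with $\lambda_{i}$ bounded in $n$. By the addition formula, the component of degree $l$ of $\int f(gR_{i})Z_{go}\,dg$ is
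\[
P_{l}(\cos(|R_{i}|/n))\,\frac{w_{l}}{2l+1}\,\xi_{l}.
\]
The Legendre factor tends to $J_{0}(|R_{i}|)$, uniformly over the window. The remaining factor is the component of degree $l$ of $\frac12DS_{n}$. Hence there are numbers $\kappa_{n}$ such that, for large $n$,
\[
\|\Pi_{2}N_{\varphi}-2\pi n^{2}\kappa_{n}(S_{n}-1)\|_{2}\leq C\varepsilon\,(n^{3}/W)^{1/2}.
\]
Take the covariance with $|\xi|^{2}$, and use $\Cov(S_{n},|\xi|^{2})=2$ and (\ref{radial}). This gives $\kappa_{n}=u\gamma(u)+O(\varepsilon)$. Since $\Var S_{n}=2\sum_{l}w_{l}^{2}/(2l+1)=O(1/nW)$ and $\varepsilon$ is arbitrary, the claim follows.
\end{proof}

To verify the hypothesis $c'(u)\neq0$ we need one example, which is also used in the next section.

\begin{lemma}\label{model}
For each $u\leq0$ there is an entire solution of $\Delta g=-g$ in the plane with the following properties. It has a non-degenerate saddle at the origin, at level $u$, as in case (ii). The boundary of the bounded component contains no other critical point.
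\end{lemma}

\begin{proof}
The square $|z_{1}|+|z_{2}|<\pi$ is a nodal domain of $\cos z_{1}+\cos z_{2}$, and its corners are non-degenerate saddles. Add to this function
\[
\delta\big(J_{0}(|z|)+\lambda\sin(z_{1}/2)\cos(\sqrt3z_{2}/2)\big),\qquad\tfrac1{10}\leq\lambda\leq\tfrac12,
\]
with $\delta>0$ small. The saddle near $(\pi,0)$ has critical value $\delta(J_{0}(\pi)+\lambda)+O(\delta^{2})$, which exceeds the values of the other three. At its level the component containing the centre is bounded and does not contain the other branch. Since $J_{0}(\pi)\approx-0.304$, the critical value is negative for $\lambda=1/10$ and zero for some larger $\lambda$. Translate the function and multiply it by a positive constant.
\end{proof}

\begin{corollary}\label{range}
The central limit theorem of Theorem \ref{main} holds in the following cases.

(a) In the scalar case: for components if $u<0$ or $u>1$; for holes if $u>0$ or $u<-1$; and for boundary curves if $|u|>1$.

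(b) In the spin case: for components, for all sufficiently large $u$.
\end{corollary}

\begin{proof}
Let $c_{0}$ and $\gamma_{0}=-c_{0}'$ correspond to $b_{0}$. In the scalar case the Hessian of $X_{\infty}^{u}$ at $o$ is $-\frac u2\mathrm{Id}$ plus a traceless matrix, whose two entries are independent and centred with variance $1/8$.

If $u>0$ there are no minima, so $\Ex M_{\infty}(u)\geq\Ex\det\nabla^{2}X_{\infty}^{u}(o)=(u^{2}-1)/4$. Hence $\gamma_{0}(u)>0$ for $u>1$.

If $u<0$ there are no maxima, so $M_{\infty}(u)\leq0$. The support of $X_{\infty}^{u}=uJ_{0}+\sum_{|m|\geq2}\zeta_{m}e_{m}$ contains every entire solution of $\Delta g=-g$ with jet $(u,0)$. By Lemma \ref{model} and stability, $\gamma_{0}(u)<0$. (Monotonicity of $c_{0}$ on these ranges was already obtained in \cite{bmm1}.)

By duality on the sphere and the symmetry $f\mapsto-f$, the mean densities of holes and of boundary curves are $c_{0}(-u)$ and $c_{0}(u)+c_{0}(-u)$. This proves (a).

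In the spin case, the Hessian is $u$ times a negative definite matrix plus a Gaussian matrix whose law does not depend on $u$. As $u\to\infty$, the contribution of maxima to $\Ex M_{\infty}(u)$ tends to infinity and that of the other points tends to zero. This proves (b).
\end{proof}

\begin{remark}
For $(\alpha,\beta)=(1,-1)$ in the scalar case, $c(u)=\frac12(2\pi)^{-3/2}ue^{-u^{2}/2}$. For a single multipole, Theorem \ref{main} then gives the variance $(u^{3}-u)^{2}e^{-u^{2}}n^{3}/(8\pi)$. This is the known value for the Euler characteristic \cite{cm}.
\end{remark}

\section{Nodal domains}

At $u=0$ the dilation used in (\ref{ibp}) and (\ref{radial}) does not move the level. We replace it by a vector field which moves about $n$ saddles whose critical values are of order $1/n$.

\begin{theorem}\label{nodal}
Let $f$ be the random spherical harmonic of degree $n$, and let $\mathcal{N}_{n}$ be its number of nodal domains. For large $n$,
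\[
cn\leq\Var\mathcal{N}_{n}\leq Cn^{3}.
\]
\end{theorem}

\begin{proof}
We have $\mathcal{N}_{n}=1+N(0)$ with $\alpha=\beta=1$, so the upper bound is Lemma \ref{upper}. For this functional $|\mu|\leq1$, and the marks change sign under $f\mapsto-f$. In this proof $\sigma=\epsilon/n$, with a small constant $\epsilon$ chosen at the end. We write $\Ex_{v}$ for expectation given $\Jt(o)=(v,0)$, where $|v|\leq n^{-3}$.

\emph{Step 1: the vector field.} Expand $f$ in the basis of harmonics with pole $x$. The coefficients of orders $0$ and $\pm1$ are proportional to $\Jt(x)$. Let $V(x)$ be the vector of those of orders $2\leq|m|\leq m_{0}$. By the estimate for Wigner's functions, the covariances between $(\Jt,V)(x)$ and $(\Jt,V)(y)$ are $O((1+r(x,y))^{-1/2})$.

Take $g$ from Lemma \ref{model} with $u=0$. Let $m_{0}$ be large, and let $\chi_{0}\geq0$ be a smooth, non-zero, $O(2)$-invariant function supported near the orbit of the corresponding coefficients of $g$. The higher modes are independent of $V$, and on a fixed disc their sum is small in $C^{2}$ with high probability. We may thus arrange that, for large $n$ and given any $V(o)\in\operatorname{supp}\chi_{0}$, the mark $\mu(o)$ equals $-1$ with probability at least $9/10$. Put $\chi(V)=\chi_{0}(V)-\chi_{0}(-V)$. Then
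\begin{equation}\label{good}
\Ex_{v}[\mu(o)\chi(V(o))]\leq-c_{1}<0.
\end{equation}
On the support of $\chi$, the traceless part of the Hessian is bounded away from zero.

Choose a smooth even function $\psi_{1}$ supported in $[-1,1]$, with $\psi_{1}(0)=1$, whose moments of orders $0,\dots,9$ vanish. Choose a smooth radial probability density $\psi_{2}$ supported in the unit disc. Define
\[
b(x)=\sigma^{-2}\psi_{1}(f(x)/\sigma)\,\psi_{2}(\nabla f(x)/\sigma)\,\chi(V(x)),\qquad h=\int b(x)Z_{x}\,dx.
\]
The integrand $b(x)Z_{x}$ is invariant under $x\mapsto-x$. Both $b(x)$ and its gradient $Db(x)$ vanish outside the event
\[
\mathcal{E}_{x}=\{|\Jt(x)|\leq2\sigma,\ V(x)\in\operatorname{supp}\chi\}.
\]

\emph{Step 2: nearby points.} There is $C_{1}$ such that, for every fixed $\rho$ and all $|j|\leq2\sigma$,
\begin{equation}\label{near}
\Pb(\mathcal{E}_{y}\mid\Jt(x)=j)\leq C_{\rho}\sigma^{5/2}\qquad\text{if }C_{1}\sigma\leq\operatorname{dist}(x,y)\leq\rho.
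\end{equation}
Write $\delta=\operatorname{dist}(x,y)$. On $\mathcal{E}_{y}$ the Hessian at $y$ has a bounded inverse, since its trace is $O(\sigma)$. If $\delta\leq\sigma^{1/10}$ and $C_{1}$ is large, Taylor's formula forces the third derivatives near $x$ to exceed $c\sigma^{-1/10}$. This has probability smaller than any power of $\sigma$.

If $\delta$ is small but at least $\sigma^{1/10}$, put $y$ on the positive real axis of the coordinates centred at $x$. Apply (\ref{cb}) to $\Jt(y)$, with the harmonics of orders $2$ and $3$ whose leading terms are $\operatorname{Re}z^{2}$, $\operatorname{Im}z^{2}$ and $\operatorname{Re}z^{3}$. The determinant is at least $c\delta^{5}$, so the probability is at most $C\sigma^{3}\delta^{-5}\leq C\sigma^{5/2}$. For $\delta$ bounded away from zero, Lemma \ref{nondeg} and compactness give $O(\sigma^{3})$.

Fix $\rho_{1}$ so large that the vectors $(\Jt,V)$ at any three points with mutual $r$-distances at least $\rho_{1}$ are uniformly non-degenerate. For a large $\rho_{2}\geq\rho_{1}$, the bound (\ref{near}) with $\rho=\rho_{1}$ remains true if we also condition on $\Jt(o)=(v,0)$, provided $r(o,x)\geq\rho_{2}$. Indeed, the three test functions can then be given vanishing jet at $o$, with bounded norms, without changing their coefficients of orders at most $3$ at $x$. Their Taylor expansions change only by $O(|z|^{4})$, and the other two cases of the argument are unaffected. By (\ref{near}) and antipodal symmetry, with or without this additional conditioning,
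\begin{equation}\label{pair}
\int_{r(x,y)\leq\rho_{1}}\Pb(\mathcal{E}_{x}\cap\mathcal{E}_{y})\,dy\leq C\sigma^{5}.
\end{equation}

\emph{Step 3: the divergence.} Let $\delta(h)=\langle\xi,h\rangle-\operatorname{div}h$. This variable is centred, and $\Ex\delta(h)^{2}\leq\Ex|h|^{2}+\Ex\|Dh\|_{HS}^{2}$ \cite{np}. For $r(x,y)>\rho_{1}$ we have $\Pb(\mathcal{E}_{x}\cap\mathcal{E}_{y})\leq C\sigma^{6}$. Together with (\ref{pair}), this gives
\begin{align*}
\Ex|h|^{2}&\leq C\sigma^{-4}(n^{2}\sigma^{5}+n^{4}\sigma^{6}),\\
\Ex\|Dh\|_{HS}^{2}&\leq C\sigma^{-6}\iint\frac{\Pb(\mathcal{E}_{x}\cap\mathcal{E}_{y})}{1+r(x,y)}\,dx\,dy\leq C(n^{2}\sigma^{-1}+n^{3}).
\end{align*}
Hence $\Ex\delta(h)^{2}\leq Cn^{3}/\epsilon$.

\emph{Step 4: the covariance.} By integration by parts, (\ref{DN}) and the Kac--Rice formula,
\begin{equation}\label{cov}
\Ex[N_{\varphi}\delta(h)]=4\pi n^{2}\int\varphi(v)\,p_{n}(v)\,\Ex_{v}\big[\mu(o)\,|\det\nabla^{2}f(o)|\,H\big]\,dv,
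\end{equation}
where $H=\int b(x)K(o,x)dx$. Split $H=H_{1}+H_{2}+H_{3}$ according to the regions
\[
r(o,x)\leq C_{1}\sigma,\qquad C_{1}\sigma<r(o,x)\leq\rho_{2},\qquad r(o,x)>\rho_{2}.
\]

The variable $H_{1}$ is bounded. Substitute $x=\sigma z$, so that $\Jt(x)/\sigma=(0,\nabla^{2}f(o)z)+o(1)$. If $C_{1}$ is large enough, then
\[
|\det\nabla^{2}f(o)|\,H_{1}=2\chi(V(o))+o_{L^{1}}(1),
\]
the factor $2$ coming from the antipode. By (\ref{good}), $H_{1}$ contributes at most $-2c_{1}+o(1)$ to the expectation in (\ref{cov}).

By (\ref{near}) and H\"older's inequality, $H_{2}$ contributes $O(\sigma^{-2}(\sigma^{5/2})^{9/10})=o(1)$.

For $H_{3}$ we estimate the second moment. By (\ref{pair}) and (\ref{decay}), the pairs with $r(x,y)\leq\rho_{1}$ contribute at most
\[
C\sigma^{-4}\sigma^{5}\int\frac{dx}{1+r(o,x)}\leq C\sigma n=C\epsilon.
\]
For the other pairs, the conditional density of $(\Jt,V)(x)$ and $(\Jt,V)(y)$ has uniformly bounded derivatives. Expand it by Taylor's formula in the variable $f(x)$. The vanishing moments of $\psi_{1}$ give $|\Ex_{v}b(x)b(y)|\leq C\sigma^{10}$, so these pairs contribute $O(n^{4}\sigma^{10})=o(1)$. Thus $H_{3}$ contributes at most $C\sqrt{\epsilon}+o(1)$ in absolute value, where $C$ does not depend on $\epsilon$.

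Now fix $\epsilon$ with $C\sqrt\epsilon<c_{1}$. Then (\ref{cov}) gives $|\Ex[N_{\varphi}\delta(h)]|\geq cn^{2}$. By Step 3 and the Cauchy--Schwarz inequality, $\Var N_{\varphi}\geq cn$. Since $\|N_{\varphi}-N(0)\|_{2}\leq1$, the theorem follows.
\end{proof}

\section{Statistical applications}

\subsection{Betti curves and tests of Gaussianity}

Consider a scalar needlet map with a narrow window, for instance the temperature map or the $E$ or $M$ map of mixed needlet coefficients. By Theorem \ref{main}(d), the leading fluctuations of all its Betti numbers, at all non-zero thresholds, are multiples of the single variable $S_{n}-1$. Hence the covariance matrix of finitely many such counts, divided by $n^{3}/W$, has asymptotic rank at most one.

Under the Gaussian hypothesis, a simultaneous deviation of a Betti curve at many thresholds is thus, to leading order, a single fluctuation of the estimated band power. A test for non-Gaussianity should first subtract the term $L_{n}$. The remainder has variance $o(n^{3}/W)$. For the polarization intensity $|F|$, part (b) of the theorem gives the same conclusion for the remainder, after regression on the sample $E$ and $M$ spectra and their cross-spectrum.

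\subsection{Cross-spectra}

Mixed needlets were introduced partly to compare a spin field with a scalar one \cite{gm2}. The cross-spectrum also governs the joint law of their Betti numbers. Let $T$ and $f_{E}$ be jointly Gaussian and isotropic, with spectra $C_{l}^{T}$, $C_{l}^{E}$ and cross-spectrum $C_{l}^{TE}$. Let $N^{T}(u)$ and $N^{E}(v)$ count the components of the excursion sets of their $n$-th multipoles, each normalized to unit variance.

\begin{corollary}
Suppose that $C_{n}^{TE}/(C_{n}^{T}C_{n}^{E})^{1/2}\to\varrho$, and that each of $u,v$ is negative or larger than one. Then the standardized pair $(N^{T}(u),N^{E}(v))$ converges in law to a Gaussian vector with correlation $\varrho^{2}$.
\end{corollary}

\begin{proof}
On these ranges $uc_{0}'(u)<0$, by the proof of Corollary \ref{range}. By Theorem \ref{main}(d), the standardized counts differ by $o_{L^{2}}(1)$ from the standardized sample spectra. These form a normalized sum of $2n+1$ independent pairs of centred squares of Gaussian variables whose correlation tends to $\varrho$. The squares have limiting correlation $\varrho^{2}$, and the classical central limit theorem applies.
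\end{proof}

The same statement holds with $M$ in place of $E$. In that case a non-zero limiting correlation would indicate a violation of parity.

Our results do not identify the limit law at $u=0$, or at thresholds where $c'(u)=0$. They also leave out windows of fixed relative width, $W\asymp n$, for which the higher chaoses are not expected to be negligible.

\end{document}
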